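# Classifying spectra determine classifying spaces: a Segal conjecture for arbitrary targets, and Miller's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ragnarsson showed that a saturated fusion system $\mathcal F$ is determined by its structured classifying spectrum, and computed the maps between classifying spectra. We show that the structured classifying spectrum determines the classifying space $B\mathcal F$ among all $p$-complete spaces. We compute the stable maps from $B\mathcal F$ to any connected $p$-complete space of finite type. We also prove Miller's conjecture, which characterizes the spaces $B\mathcal F$ by the existence of a transfer. The main tool is a Segal conjecture for spaces whose homotopy groups are finite $p$-groups.

## 1. Introduction

Fix a prime $p$. Homology and cohomology have $\mathbb F_p$-coefficients, homotopies are unpointed, and $p$-completion of spaces is that of Bousfield–Kan. Put
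$$\mathbb S[X]=(\Sigma^\infty_+X)^\wedge_p,\qquad \{X,Y\}=[\mathbb S[X],\mathbb S[Y]].$$
A map of spaces and the stable map it induces have the same name. Smash products of the spectra $\mathbb S[X]$ are $p$-completed. The diagonal $\Delta$ and the collapse $c\colon X\to *$ make $\mathbb S[X]$ a coalgebra in the stable homotopy category.

A space has *finite type* if each $H_i(X)$ is finite. It is *$p$-finite* if it has finitely many components, each with finitely many nonzero homotopy groups, all of which are finite $p$-groups.

### Previous results

A saturated fusion system $\mathcal F$ over a finite $p$-group $S$ has a $p$-complete classifying space $\theta\colon BS\to B\mathcal F$, unique under $BS$ [BLO1, Ch, Ol]. Up to a sphere summand, $\theta\colon\mathbb S[BS]\to\mathbb S[B\mathcal F]$ is the *structured classifying spectrum* of [R1]. It has a canonical section $t_{\mathcal F}$.

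**Reconstruction.** Theorem A of [R1] recovers $\mathcal F$ from the structured classifying spectrum. With Chermak's theorem, this distinguishes $B\mathcal F$ from the classifying spaces of other saturated fusion systems. It says nothing about other spaces. The spectrum alone does not determine $\mathcal F$ [MP, Example 5.2].

**Stable maps.** Theorem B of [R1] computes $\{B\mathcal F_1,B\mathcal F_2\}$, using the Segal conjecture [Ca, LMM]. Classifying spaces of compact Lie groups are allowed as targets in [MSZ, R2]. For elementary abelian source groups, general targets were studied by Lannes and Zarati [LZ, La]. Recent extensions of the Segal conjecture treat norms of bounded below spectra [Ni], and spectra whose homology is complete at the augmentation ideal of the Steenrod algebra [BS, Su]. The latter class includes suspension spectra of finite type spaces with locally finite cohomology.

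**Miller's conjecture.** A *retractive transfer* for $f\colon BS\to X$ is a map $t\colon\mathbb S[X]\to\mathbb S[BS]$ such that
$$ft=1,\qquad (1\wedge t)\Delta_X=(f\wedge1)\Delta_{BS}\,t. \tag{1}$$
The map $\theta$ has one [R3]. Miller conjectured the converse, for $X$ nilpotent and $p$-complete and $H^*BS$ finite over $H^*X$. Ragnarsson proved this for elementary abelian $S$ [R3]. Ragnarsson and Stancu [RS] proved it for general $S$ under three extra hypotheses: $tf$ is dominant, the maps $[BP,X]\to\{BP,X\}$ are injective, and $f$ preserves centric subgroups. To my knowledge the general case has remained open.

### New results

**Theorem A.** *Let $\mathcal F$ be a saturated fusion system over a finite $p$-group $S$. Let $X$ be any $p$-complete space and $e\colon\mathbb S[B\mathcal F]\to\mathbb S[X]$ an equivalence of spectra. The following are equivalent.*

1. *$e$ is induced by a homotopy equivalence $B\mathcal F\to X$.*
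2. *$e\theta$ is induced by a map $BS\to X$.*
3. *$\Delta e=(e\wedge e)\Delta$ in the stable homotopy category.*

Thus $B\mathcal F$ is determined among all $p$-complete spaces by its structured classifying spectrum. It is also determined by the classifying spectrum and the homotopy class of its diagonal, with no higher coherence data.

Let $I_{\mathcal F}(X)$ be the set of pairs $(P,g)$ with $P\le S$ and $g\in[BP,X]$, modulo isomorphisms of subgroups in $\mathcal F$. For $X$ as in the next theorem it is a profinite set (§4). For a limit $I=\lim I_n$ of finite sets, write $\mathbb Z_p[[I]]=\lim\mathbb Z_p[I_n]$. If $I$ is finite, this is the free $\mathbb Z_p$-module on $I$.

**Theorem B.** *Let $X$ be a connected $p$-complete space of finite type.*

1. *For every saturated fusion system $\mathcal F$ over a finite $p$-group, $(P,g)\mapsto g\circ tr_P\circ t_{\mathcal F}$ induces an isomorphism*
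$$\mathbb Z_p[[I_{\mathcal F}(X)]]\cong\{B\mathcal F,X\}.$$
2. *For every finite $p$-group $P$, the map $[BP,X]\to\{BP,X\}$ is injective. Its image consists of the $x$ with $\Delta x=(x\wedge x)\Delta$ and $cx=c$.*

When $X$ is the classifying space of a saturated fusion system, this contains Theorems A and B of [R1]. It also extends both to $p$-local compact groups (Corollary 4.1).

**Theorem C (Miller's conjecture).** *Let $S$ be a finite $p$-group, $X$ a $p$-complete space, and $f\colon BS\to X$ a map with a retractive transfer. Then there are a retraction $r\colon S\to S_0$ onto a subgroup, a saturated fusion system $\mathcal F$ over $S_0$, and a homotopy equivalence $h\colon B\mathcal F\to X$ with $f\simeq h\circ\theta\circ Br$. If $H^*BS$ is finite over $H^*X$, then $S_0=S$.*

All three theorems rest on the following.

**Theorem D.** *Let a finite $p$-group $P$ act on a $p$-finite space $Y$. There is a natural equivalence*
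$$\bigvee_{(Q)}\mathbb S\big[(Y^{hQ})_{hW_PQ}\big]\simeq\mathbb S[Y]^{hP},$$
*where $Q$ runs over the conjugacy classes of subgroups of $P$ and $W_PQ=N_P(Q)/Q$.*

The case $Y=*$ is Carlsson's theorem for $p$-groups, which the proof of Theorem D does not use. For $|P|=p$ we combine Lannes' theory with the Singer construction. The general case follows by induction, because $p$-finite spaces are closed under both homotopy orbits and homotopy fixed points. Theorem D shows that the continuous homology of $\operatorname{Map}(BP,X)$ depends only on the spectrum $\mathbb S[X]$, and this leads to Theorem A.

### Facts about fusion systems

For $Q\le S$ and $g\colon BQ\to Y$ write $[Q,g]=g\circ tr_Q\in\{BS,Y\}$, and abbreviate $[Q,B\psi]$ to $[Q,\psi]$. By the Segal conjecture, $\{BS,BS\}$ is the $p$-completion of the double Burnside ring $A(S,S)$. An element $\Omega$ of either ring is

- *$\mathcal F$-generated* if it is a linear combination of the $[Q,\varphi]$ with $\varphi$ in $\mathcal F$;
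- *right stable* if $\Omega\circ B\varphi=\Omega|_{BQ}$ for all $\varphi\in\operatorname{Hom}_{\mathcal F}(Q,S)$;
- *left stable* if $tr_\varphi\circ\Omega=tr_Q\circ\Omega$ for all such $\varphi$.

The *degree* is the linear function with $\deg[Q,g]=|S:Q|$. We use the following results. In (F1)–(F3), $\mathcal F$ is saturated.

**(F1)** [BLO1, Theorem 4.4] For $P\le S$, a homomorphism $\varphi\colon P\to S$ lies in $\mathcal F$ if and only if $\theta B\varphi\simeq\theta|_{BP}$. If $P$ is $\mathcal F$-centric, then
$$BZ(P)\simeq\operatorname{Map}(BP,BS)_{\rm incl}\to\operatorname{Map}(BP,B\mathcal F)_{\theta|BP}$$
is an equivalence.

**(F2)** [BLO1, §2], [AKO, §III.5], [Ch, Ol] Let $\mathcal O$ be the category of $\mathcal F$-centric subgroups with morphism sets $\operatorname{Inn}(Q)\backslash\operatorname{Hom}_{\mathcal F}(P,Q)$. For any lift $\widetilde B$ to spaces of the homotopy functor $P\mapsto BP$ on $\mathcal O$, we have $(\operatorname{hocolim}\widetilde B)^\wedge_p\simeq B\mathcal F$ under $BS$.

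**(F3)** [R1, §§4, 7, 10] We have $\theta t_{\mathcal F}=1$. The idempotent $\omega_{\mathcal F}=t_{\mathcal F}\theta$ is $\mathcal F$-generated, left and right stable, and of degree $1$.

**(F4)** [Pu], [RS, Theorem A] A fusion system $\mathcal F$ is saturated if $A(S,S)$ contains an $\mathcal F$-generated, left and right stable element of degree prime to $p$.

## 2. An algebraic theorem

Let $C$ be the group of order $p$ and $H=H^*BC$. Let $y\in H^2$ be the Euler class of a faithful character $\lambda$, and put $\widehat H=H[y^{-1}]$. Let $A$ be the Steenrod algebra. Projection to degree $-1$ is an $A$-linear map $\operatorname{res}\colon\widehat H\to\Sigma^{-1}\mathbb F_p$, and the pairing $(a,b)\mapsto\operatorname{res}(ab)$ is perfect.

Let $\mathcal U$ be the category of unstable $A$-modules. Let $H\text{-}\mathcal U$ be the category of unstable modules with an $H$-action satisfying the Cartan formula. The modules $F(n)$ and $J(n)$ are defined by $\operatorname{Hom}_{\mathcal U}(F(n),N)=N^n$ and $\operatorname{Hom}_{\mathcal U}(N,J(n))=(N^n)^*$. The module $J(n)$ is finite and vanishes above degree $n$.

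A *Tor-equivalence* is a map inducing an isomorphism on $\operatorname{Tor}^A_*(\mathbb F_p,-)$. By duality and the five lemma, it induces an isomorphism on $\operatorname{Ext}^*_A(-,L)$ for every finite $L$. We recall four results.

**(U1)** [La] For $V$ elementary abelian, the left adjoint $T_V$ of $H^*BV\otimes-$ on $\mathcal U$ is exact and preserves tensor products. We have $T_VH=\prod_{\varphi\colon V\to C}H$, and the $\varphi$-component of the unit $H\to H^*BV\otimes T_VH$ is induced by $(v,z)\mapsto\varphi(v)+z$. Write $T=T_C=\mathrm{id}\oplus\overline T$.

**(U2)** [La, Chapter 4] The left adjoint $\operatorname{Fix}\colon H\text{-}\mathcal U\to\mathcal U$ of $H\otimes-$ is exact. By adjunction $\operatorname{Fix}(H\otimes N)=TN$, and the counit is the projection $TN\to N$ with kernel $\overline TN$.

**(U3)** [LS] Every unstable module embeds in a direct sum of modules $H^*BV\otimes J(n)$.

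**(U4)** [AGM], [LNR, §3] The Singer construction on an $A$-module $N$ is an $A$-module $\mathcal RN$ with a Tor-equivalence $\epsilon\colon\mathcal RN\to\Sigma^{-1}N$. (It is $\Sigma^{-1}R_+N$ in [LNR].) It is the free $\widehat H$-module $\widehat H\otimes N$, with a twisted $A$-action satisfying the Cartan formula for multiplication by $\widehat H$. For $0\ne a\in\widehat H^i$, the map $x\mapsto\epsilon(a\otimes x)$ is a Steenrod operation of degree $i+1$. It is zero for $i<-1$ and a nonzero scalar for $i=-1$.

For $M\in H\text{-}\mathcal U$ put $\widehat M=M[y^{-1}]$. The unit $M\to H\otimes\operatorname{Fix}M$ gives a natural $A$-linear map
$$\rho_M\colon\widehat M\to\widehat H\otimes\operatorname{Fix}M\xrightarrow{\operatorname{res}\otimes1}\Sigma^{-1}\operatorname{Fix}M .$$

**Theorem 2.1.** *The map $\rho_M$ is a Tor-equivalence for every $M\in H\text{-}\mathcal U$.*

We need two lemmas. Both are close to known results about Fix. In particular, see [Po] for the second at $p=2$.

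**Lemma 2.2.** *If $\operatorname{Fix}M=0$, then $\widehat M=0$.*

*Proof.* For any $V$, the $T_VH$-module $T_VM$ splits as $\bigoplus_\varphi M_\varphi$, with $M_\varphi\in H\text{-}\mathcal U$. Let $\varphi\ne0$ and $L=\mathbb F_p\otimes_HM_\varphi$. The surjection $T_VM\to L$ is adjoint to a map $M\to H^*BV\otimes L$, which is $H$-linear via $\varphi^*$. Since $\varphi$ is split surjective, the target has the form $H\otimes L'$. As $\operatorname{Fix}M=0$, the map is zero. Hence $L=0$, and so $M_\varphi=0$ because it is bounded below. Thus only $\varphi=0$ contributes, and the unit $\eta\colon M\to H^*BV\otimes T_VM$ satisfies
$$\eta(y^kx)=(1\otimes y^k)\eta(x).$$
Every $A$-linear map $M\to H^*BV\otimes J(n)$ has the form $(1\otimes g)\eta$. It therefore kills $y^kM$ when $2k>n$.

Now fix a homogeneous $x\in M$ and put $z_j=y^{p^j}x$. For large $j$, instability and the Cartan formula give $P^{p^j}z_j=z_{j+1}$, where $P^i=Sq^{2i}$ if $p=2$. So the $z_j$ lie in a finitely generated $A$-submodule. Under an embedding as in (U3) they therefore lie in a fixed finite sub-sum. By the first paragraph, $z_j=0$ for large $j$. ∎

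**Lemma 2.3.** *For $N\in\mathcal U$ there is a subobject $R\subseteq H\otimes N$ in $H\text{-}\mathcal U$ such that the adjoint map $\mu\colon\operatorname{Fix}R\to N$ is an isomorphism and $\rho_R$ is a Tor-equivalence.*

*Proof.* Give $\widehat H\otimes N$ the diagonal $A$-action. The residue pairing embeds it in the internal Hom of $A$-modules $\underline{\operatorname{Hom}}(\widehat H,\Sigma^{-1}N)$. The image consists of the maps that vanish in all but finitely many degrees. There is also a map
$$\mathcal RN\to\underline{\operatorname{Hom}}(\widehat H,\Sigma^{-1}N)$$
adjoint to multiplication followed by $\epsilon$. Both maps are linear over $A$ and over $\widehat H$. By (U4) and instability of $N$, the second lands in the image of the first. We obtain a map
$$j\colon\mathcal RN\to\widehat H\otimes N,\qquad(\operatorname{res}\otimes1)j=\epsilon,$$
linear over $A$ and $\widehat H$. By (U4), $j(1\otimes x)$ is a nonzero multiple of $1\otimes x$ plus terms of higher degree in $N$. Hence $j$ is injective.

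Put $R=(H\otimes N)\cap j(\mathcal RN)$. Then $\widehat R=j(\mathcal RN)$, and under this identification $(\Sigma^{-1}\mu)\rho_R=\epsilon$. It remains to show that $\mu$ is an isomorphism. For finite $L\in\mathcal U$ consider
$$\operatorname{Hom}_{\mathcal U}(N,L)\xrightarrow{\mu^*}\operatorname{Hom}_{\mathcal U}(\operatorname{Fix}R,L)\xrightarrow{\rho_R^*}\operatorname{Hom}_A(\widehat R,\Sigma^{-1}L).$$
The composite is $\epsilon^*$, which is bijective. The second map is injective, since an $\widehat H$-linear map $\widehat R\to\widehat H\otimes L$ is determined by its composite with $\operatorname{res}\otimes1$. So $\mu^*$ is bijective. Taking $L=J(n)$ for all $n$ finishes the proof. ∎

*Proof of Theorem 2.1.* Call $M$ *good* if $\rho_M$ is a Tor-equivalence. The functors $M\mapsto\widehat M$ and $\operatorname{Fix}$ are exact and preserve sums. So sums of good modules are good, and if two terms of a short exact sequence are good, so is the third.

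We first show by induction on $d$ that $M$ is good whenever $\overline T^{\,d}\operatorname{Fix}M=0$. The case $d=0$ is Lemma 2.2.

Let $d\ge1$ and $N=\operatorname{Fix}M$. Consider any map $u\colon M'\to H\otimes N$ whose adjoint $\operatorname{Fix}M'\to N$ is an isomorphism. By (U2), $\operatorname{Fix}u$ is injective with cokernel $\overline TN$. Thus
$$\operatorname{Fix}(\ker u)=0,\qquad\operatorname{Fix}(\operatorname{coker}u)\cong\overline TN.$$
By induction $\ker u$ and $\operatorname{coker}u$ are good. So $M'$ is good if and only if $H\otimes N$ is. Taking $u$ to be the inclusion of Lemma 2.3 shows that $H\otimes N$ is good. Taking $u$ to be the unit of $M$ then shows that $M$ is good.

By adjunction $\overline TF(n)=\bigoplus_{i<n}F(i)$. So $\overline T^{\,n+1}$ kills $\operatorname{Fix}(H\otimes F(n))=TF(n)$, and $H\otimes F(n)$ is good. An arbitrary $M$ has a resolution $M_\bullet\to M$ by sums of such modules. Then $\rho$ is a map between resolutions of $\widehat M$ and of $\Sigma^{-1}\operatorname{Fix}M$, and is a Tor-equivalence termwise. Comparing the two first-quadrant hyper-Tor spectral sequences shows that $M$ is good. ∎

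## 3. Proof of Theorem D

If a finite $p$-group $P$ acts on a $p$-finite space $Y$, then $Y_{hP}$ and $Y^{hP}$ are $p$-finite (possibly empty). The second assertion follows by Postnikov induction. We use two further results.

**(T1)** [La, Chapters 3–4], see also [Mo]. If $C$ acts on a $p$-finite space $Y$, the map $\operatorname{Fix}H^*(Y_{hC})\to H^*(Y^{hC})$ induced by $BC\times Y^{hC}\to Y_{hC}$ is an isomorphism.

**(T2)** [CMP], [LNR, Proposition 2.2] For a tower $\{E_n\}$ of bounded below spectra with finite type homology, there is a natural strongly convergent spectral sequence
$$\operatorname{Ext}_A(\operatorname{colim}H^*E_n,\mathbb F_p)\Rightarrow\pi_*(\operatorname{holim}E_n)^\wedge_p.$$
So a map of such towers that induces a Tor-equivalence on $\operatorname{colim}H^*$ induces a $p$-adic equivalence of homotopy limits.

Call a $P$-CW complex $Z$ *cofree* if $Z^Q\to Z^{hQ}$ is a weak equivalence for all $Q\le P$. Call a genuine $P$-spectrum $E$ *complete* if $E^Q\to E^{hQ}$ is a $p$-adic equivalence for all $Q\le P$. Write $bE=F(EP_+,E)$ for the Borel completion.

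**Theorem 3.1.** *If $P$ is a finite $p$-group and $Z$ is a cofree $P$-CW complex with $p$-finite underlying space, then $E=\Sigma^\infty_PZ_+$ is complete.*

*Proof.* **The case $P=C$.** By isotropy separation, we must show that the composite
$$\gamma\colon\Sigma^\infty_+Z^C\to(\Sigma^\infty_+Z^C)^{tC}\to(\Sigma_+^\infty Z)^{tC}$$
is a $p$-adic equivalence. For any spectrum $D$ with $C$-action there is a natural equivalence $D^{tC}\simeq\operatorname{holim}_n\Sigma(S^{-n\lambda}\wedge D)_{hC}$ [GM, §16]. Put $M=H^*(Z_{hC})$. By the Thom isomorphism, the tower for $D=\Sigma^\infty_+Z$ satisfies the hypotheses of (T2), and the colimit of its cohomology is $\Sigma\widehat M$.

For $D$ the sphere, the unit gives maps $u_n\colon S^0\to\Sigma BC^{-n\lambda}$. These induce a map $\Sigma\widehat H\to\mathbb F_p$. It is nonzero, because the Hurewicz images of the $u_n$ represent $1\in\pi_0(H\mathbb F_p^{tC})=\mathbb F_p$. So it is a nonzero multiple of the residue.

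For a space $K$ with trivial action, the corresponding map $\Sigma^\infty_+K\to\Sigma BC^{-n\lambda}\wedge K_+$ is $u_n\wedge K_+$. Indeed, it is a natural transformation between functors of $K$ that preserve homotopy colimits, so it is determined by its value at a point.

It follows that, up to a nonzero scalar, $\gamma$ induces the suspension of
$$\widehat M\to\widehat H\otimes H^*(Z^C)\xrightarrow{\operatorname{res}\otimes1}\Sigma^{-1}H^*(Z^C).$$
Since $Z^C\simeq Z^{hC}$, (T1) identifies this map with $\rho_M$. Now apply Theorem 2.1 and (T2).

**The general case.** We use induction on $|P|$, so only the $P$-fixed points need to be treated. Choose a central subgroup $C$ of order $p$ and put $\overline P=P/C$. Let $\mathcal E$ be the universal $P$-space for the family of subgroups meeting $C$ trivially. These are exactly the subgroups not containing $C$. Isotropy separation and the Adams isomorphism [LMS, II.7 and II.9] give a cofibre sequence of genuine $\overline P$-spectra
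$$\Sigma^\infty_{\overline P}Z'_+\to E^C\to\Sigma^\infty_{\overline P}(Z^C)_+,\qquad Z'=(\mathcal E\times Z)/C. \tag{2}$$
The underlying spaces $Z'\simeq Z_{hC}$ and $Z^C\simeq Z^{hC}$ are $p$-finite. We claim that both are cofree $\overline P$-spaces.

Let $C\le Q\le P$ and $K=Q/C$. For $Z^C$ the claim follows from
$$(Z^C)^K=Z^Q\simeq Z^{hQ}\simeq(Z^{hC})^{hK}.$$
A point of $Z'$ is fixed by $K$ exactly when the $Q$-stabilizer of a lift is a complement $R$ to $C$ in $Q$. As $C$ is central, $R$ does not depend on the lift. Hence
$$(Z')^K=\coprod_R(\mathcal E^R\times Z^R)/C\simeq\coprod_R(Z^R)_{hC}.$$
In the same way $(\mathcal E/C)^K\simeq\coprod_RBC$.

The space $(\mathcal E/C)^{hK}$ is the space of sections of $BQ\to BK$. It has one component for each complement $R$. Since $Q=C\times R$, that component is $\operatorname{Map}(BR,BC)_0\simeq BC$. So $(\mathcal E/C)^K\to(\mathcal E/C)^{hK}$ is an equivalence. The map $(Z')^K\to(Z')^{hK}$ lies over this equivalence. On fibres over the $R$-component it is the equivalence $Z^R\to Z^{hR}$. This proves the claim.

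By induction and (2), the $\overline P$-spectrum $E^C$ is complete. So is $(bE)^C$, since $E^{hQ}\simeq(E^{hC})^{hK}$. The map $E^C\to(bE)^C$ is a $p$-adic equivalence of underlying spectra, by the case $P=C$. It is therefore a $p$-adic equivalence on homotopy $\overline P$-fixed points, and hence on $\overline P$-fixed points. The latter map is $E^P\to E^{hP}$. ∎

For Theorem D, let $Z$ be a $P$-CW approximation of $\operatorname{Map}(EP,Y)$. It is cofree, with $Z^Q\simeq Y^{hQ}$. Theorem 3.1 and the tom Dieck splitting [LMS, V.11] give the stated equivalence. ∎

On $\pi_0$, the tom Dieck splitting sends a point of $Z^Q$ to its transfer from $Q$ to $P$. Taking the action on $Y$ to be trivial, we get:

**Corollary 3.2.** *For $p$-finite $Y$, the $\mathbb Z_p$-module $\{BP,Y\}$ is free on the elements $[Q,g]$, indexed by the $P$-conjugacy classes of pairs $Q\le P$, $g\in[BQ,Y]$.*

## 4. Proof of Theorem B

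Let $X$ be connected, $p$-complete and of finite type. Let $X_n$ be the $n$th Postnikov section of the $n$th stage of its Bousfield–Kan tower. The $X_n$ are connected and $p$-finite, and
$$X\simeq\operatorname{holim}X_n,\qquad H^*X\cong\operatorname{colim}H^*X_n$$
[BK, III.6]. By (T2), $\mathbb S[X]\simeq\operatorname{holim}\mathbb S[X_n]$.

The spaces $\operatorname{Map}(BP,X_n)$ have finite homotopy groups. By Theorem D, the spectra $\mathbb S[X_n]^{hP}$ have homotopy groups finitely generated over $\mathbb Z_p$. So the $\lim^1$ terms vanish, and
$$[BP,X]=\lim[BP,X_n],\qquad\{BP,X\}=\lim\{BP,X_n\}. \tag{3}$$
Since $\mathbb S[B\mathcal F]$ is a retract of $\mathbb S[BS]$, we also have $\{B\mathcal F,X\}=\lim\{B\mathcal F,X_n\}$. Orbits of finite groups commute with limits of towers of finite sets, so $I_{\mathcal F}(X)=\lim I_{\mathcal F}(X_n)$. This defines the profinite structure.

By these limit formulas, it suffices to prove Theorem B for a connected $p$-finite space $Y$.

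### Part 1

We follow the argument of [R1, §5]. The elements $[P,g]t_{\mathcal F}$ span $\{B\mathcal F,Y\}$ by Corollary 3.2. They depend only on the class of $(P,g)$ in $I_{\mathcal F}(Y)$, because $t_{\mathcal F}=\omega_{\mathcal F}t_{\mathcal F}$ and $\omega_{\mathcal F}$ is left stable.

To prove independence, compose with $\theta$. By the double coset formula, $[P,g]\omega_{\mathcal F}$ is a combination of elements $[Q,gB\varphi]$ with $\varphi\in\operatorname{Hom}_{\mathcal F}(Q,P)$. Each such pair is either $\mathcal F$-conjugate to $(P,g)$ or has $|Q|<|P|$. The total degree is $|S:P|$, while terms of the second kind have degree divisible by $p|S:P|$. So a term of the first kind has nonzero coefficient.

In a nontrivial linear relation, choose a class $(P,g)$ that occurs with $|P|$ maximal. Its terms of the first kind arise from no other class in the relation, so they cannot cancel. This contradiction proves part 1.

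### Marks

Let $S$ be a finite $p$-group, $Y$ a $p$-finite space, $x\in\{BS,Y\}$ and $P\le S$. Expand $x|_{BP}$ in the basis of Corollary 3.2, and let $a_g$ be the coefficient of $[P,g]$. Define the *mark*
$$m_P(x)=\sum_ga_g\,g\in\mathbb Z_p\big[[BP,Y]\big].$$
Marks are linear in $x$ and natural for maps of spaces $Y\to Y'$. They have three further properties.

**(M1)** $m_P((x\wedge x')\Delta)=m_P(x)\otimes m_P(x')$.

Indeed, the product of maps of spaces $g$ and $g'$ is $(g,g')$. By Frobenius reciprocity, the product of any element with a transfer from a proper subgroup is again such a transfer.

**(M2)** $m_P([Q,g])=\sum g\circ Bc_{s^{-1}}|_{BP}$, summed over the cosets $sQ\in S/Q$ with $s^{-1}Ps\le Q$.

Here $c_{s^{-1}}$ denotes conjugation. This is the double coset formula.

**(M3)** Suppose $x\neq0$, and let $P$ have the largest order among subgroups occurring in $x$. Let $\sum a_i[P,g_i]$ be the part of $x$ whose subgroups are conjugate to $P$, with $a_i\ne0$ and the $g_i$ in distinct $W_SP$-orbits. Then
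$$m_P(x)=\sum_ia_i\sum_{w\in W_SP}w\cdot g_i .$$
In particular each $g_i$ has nonzero coefficient in $m_P(x)$. This follows from (M2).

### Part 2

We write $S$ for the given $p$-group. Injectivity follows from Corollary 3.2, and maps of spaces commute with $\Delta$ and $c$.

Conversely, suppose that $x\in\{BS,Y\}$ commutes with $\Delta$ and $c$. By (M1), the coefficients of $m_P(x)$ satisfy $a_ga_{g'}=\delta_{gg'}a_g$, and $cx=c$ gives $\sum a_g=1$. So $m_P(x)$ is a single class $g_P\in[BP,Y]$.

Suppose $x'=x-[S,g_S]$ is nonzero, and apply (M3) to it. The subgroup $P$ obtained is proper, so $p$ divides $|W_SP|$. The mark
$$m_P(x')=g_P-g_S|_{BP}$$
is nonzero, so $g_S|_{BP}$ has coefficient $-1$ in it. But this class is fixed by $W_SP$, so by (M3) its coefficient is divisible by $p$. This is a contradiction, and $x=g_S$. ∎

**Corollary 4.1.** *Let $(S',\mathcal F',\mathcal L')$ be a $p$-local compact group, with classifying space $\theta'\colon BS'\to X$.*

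1. *For every subgroup $P\le S'$, finite or not, a homomorphism $\varphi\colon P\to S'$ lies in $\mathcal F'$ if and only if $\theta'B\varphi=\theta'|_{BP}$ in $\{BP,X\}$.*
2. *For $\mathcal F$ saturated over a finite $p$-group $S$, the module $\{B\mathcal F,X\}$ is free of finite rank. It has a basis indexed by the $(\mathcal F,\mathcal F')$-conjugacy classes of pairs $(P\le S,\ \psi\colon P\to S')$.*

*Proof.* The space $X$ is connected, $p$-complete [BLO2] and of finite type [BCHV]. For discrete $p$-toral $P$, the set $[BP,X]$ is $\operatorname{Hom}(P,S')$ modulo $\mathcal F'$-conjugacy, and it is finite when $P$ is finite [BLO2, Theorem 6.3 and §1]. With Theorem B(1) this gives part 2. It also gives the "only if" in part 1.

For the converse, write $P$ as an increasing union of finite subgroups $P_k$. By Theorem B(2), each $\varphi|_{P_k}$ lies in $\mathcal F'$. Then $\varphi$ lies in $\mathcal F'$ by the third saturation axiom of [BLO2]. ∎

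## 5. Proof of Theorem A

Fix a finite $p$-group $P$. For a spectrum $D$ with trivial action, define
$$h^P_*(D)=H_*(\Phi^PbD),$$
where $\Phi^P$ denotes geometric fixed points. This is a functor on the stable homotopy category.

For a space $Y$, let $Z$ be a $P$-CW approximation of $\operatorname{Map}(EP,Y)$. Applying $\Phi^P$ to $\Sigma^\infty_PZ_+\to b\mathbb S[Y]$ gives a map
$$H_*\operatorname{Map}(BP,Y)\to h^P_*(\mathbb S[Y]),$$
natural in $Y$. By Theorem 3.1 it is an isomorphism when $Y$ is $p$-finite.

**Proposition 5.1.** *For $X$ and $\{X_n\}$ as in §4, the maps $X\to X_n$ induce an isomorphism*
$$h^P_*(\mathbb S[X])\cong\lim_nH_*\operatorname{Map}(BP,X_n).$$

*Proof.* Put $G_n=b\mathbb S[X_n]$ and $G=b\mathbb S[X]\simeq\operatorname{holim}G_n$. By Theorem D, all fixed point spectra of the $G_n$ are connective. So those of $G$ have no homotopy below degree $-1$.

Let $U$ be the reduced regular representation of $P$. Put $K=H\mathbb F_p\wedge S^{\infty U}$, with $H\mathbb F_p$ inflated from the trivial group. Then $h^P_i(D)=\pi_i^P(K\wedge bD)$.

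The spectrum $H\mathbb F_p$ has a CW structure with finite skeleta. Let $K_m$ be the smash product of its $m$-skeleton with $S^{mU}$. This is a finite $P$-spectrum, and the connectivity of $K_m\to K$ tends to infinity with $m$. So in any fixed range of degrees we may replace $K$ by one $K_m$, simultaneously for $G$ and all $G_n$.

Smashing with $K_m$ commutes with homotopy limits. The groups $h^P_i(\mathbb S[X_n])$ are finite, so the Milnor sequence gives the result. ∎

**Lemma 5.2.** *Let $M\to\{M_n\}$ be a map from a connected $p$-finite space to a tower of connected $p$-finite spaces. Then $M\to\operatorname{holim}M_n$ is an equivalence if and only if $H_*M\to\lim H_*M_n$ is an isomorphism.*

*Proof.* A map of towers of finite groups is a pro-isomorphism exactly when it is an isomorphism on limits. So the two conditions say that the map is a pro-isomorphism on homotopy groups and on homology, respectively. These are equivalent for towers of $\mathbb F_p$-nilpotent spaces [BK, III.3 and III.6]. ∎

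We now prove Theorem A. The space $X$ has the homology of $B\mathcal F$, so it is connected and of finite type.

The implication (1)⇒(3) is clear. If (3) holds, then $e$ also preserves counits, since the counit of a coalgebra is unique. Theorem B(2), applied to $e\theta$, then gives (2).

Assume (2), and choose $f\colon BS\to X$ inducing $e\theta$.

**Step 1: components of mapping spaces.** For $P\le S$ we have maps
$$H_*\operatorname{Map}(BP,BS)\xrightarrow{\ \theta_*\ }h^P_*(\mathbb S[B\mathcal F])\xrightarrow[\cong]{\ e_*\ }h^P_*(\mathbb S[X])$$
with composite $f_*$. Since $\theta$ has a stable section, $\theta_*$ and $f_*$ are surjective. They have the same kernel.

By (3) and Proposition 5.1, the elements of $[BP,X]$ are linearly independent in $h_0^P(\mathbb S[X])$, and likewise for $B\mathcal F$. So every map $BP\to X$ is homotopic to $fB\psi$ for some $\psi\colon P\to S$, and
$$fB\psi\simeq fB\psi'\iff\theta B\psi\simeq\theta B\psi'. \tag{4}$$

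**Step 2: centric subgroups.** The set $[BP,X]$ is finite by Step 1. So the tower of finite sets $[BP,X_n]$ is pro-isomorphic to it, and
$$h^P_*(\mathbb S[X])=\bigoplus_{g\in[BP,X]}\lim_nH_*\big(\operatorname{Map}(BP,X_n)_g\big).$$
Since $f_*$ is onto, the $g$-summand is the image of the homology of those components of $\operatorname{Map}(BP,BS)$ that lie over $g$. The same holds for $B\mathcal F$. By (4), $e_*$ therefore carries the summand of $\theta B\psi$ isomorphically onto the summand of $fB\psi$.

Also $\operatorname{Map}(BP,X)_g\simeq\operatorname{holim}\operatorname{Map}(BP,X_n)_g$, because the limit of a tower of connected spaces with finite fundamental groups is connected. Again the same holds for $B\mathcal F$.

Let $P$ be $\mathcal F$-centric. By (F1) and Lemma 5.2, the homology of $\operatorname{Map}(BP,BS)_{\rm incl}$ maps isomorphically onto the summand of $\theta|_{BP}$. So it maps isomorphically onto the summand of $f|_{BP}$. By Lemma 5.2 again,
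$$\operatorname{Map}(BP,BS)_{\rm incl}\xrightarrow{\ \simeq\ }\operatorname{Map}(BP,X)_{f|BP}. \tag{5}$$

**Step 3: the map $B\mathcal F\to X$.** Consider the objects $f|_{BP}\colon BP\to X$, for centric $P$, in the $\infty$-category of spaces over $X$. The space of morphisms from $P$ to $Q$ is the homotopy fibre of
$$\operatorname{Map}(BP,BQ)\to\operatorname{Map}(BP,X)$$
over $f|_{BP}$. By (4) and (F1), the components that map to the component of $f|_{BP}$ are indexed by the classes $[\varphi]\in\operatorname{Inn}(Q)\backslash\operatorname{Hom}_{\mathcal F}(P,Q)$.

Each of these components maps by an equivalence. This follows from (5) for the centric subgroup $\varphi(P)$, since $C_Q(\varphi P)=C_S(\varphi P)$. So the morphism spaces are homotopy discrete, and these objects form a copy of the category $\mathcal O$ of (F2).

Forgetting the maps to $X$ gives a lift $\widetilde B$ of the homotopy functor $P\mapsto BP$. By construction there is a map $\operatorname{hocolim}\widetilde B\to X$ extending $f$. Since $X$ is $p$-complete, (F2) gives $h\colon B\mathcal F\to X$ with $h\theta\simeq f$. Stably,
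$$h=h\theta t_{\mathcal F}=ft_{\mathcal F}=e\theta t_{\mathcal F}=e.$$
So $h$ is a homology isomorphism between $p$-complete spaces, and hence a homotopy equivalence. This proves (1). ∎

## 6. Proof of Theorem C

Ragnarsson and Stancu [RS] discovered that Frobenius reciprocity produces a saturated fusion system. Steps 1–4 give a version of their argument that needs no dominance hypothesis. Step 5 applies Theorem A.

Since $H_*X$ is a retract of $H_*BS$, the space $X$ is connected and of finite type. For homomorphisms $\psi,\psi'\colon P\to S$, write $\psi\sim\psi'$ if $fB\psi\simeq fB\psi'$. Let $\iota_P$ denote the inclusion of $P\le S$.

**Step 0: reduction.** The endomorphisms of $S$ equivalent to the identity form a finite monoid. Choose one whose image has the least possible order. Replacing it by a power, we may assume that it is idempotent, so it is a retraction $r$ onto a subgroup $S_0$.

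Put $f_0=f|_{BS_0}$. Then $f\simeq f_0Br$, and (1) shows that $Br\circ t$ is a retractive transfer for $f_0$. By minimality, every endomorphism $\sigma$ of $S_0$ with $f_0B\sigma\simeq f_0$ is bijective.

Suppose $r$ kills a subgroup $C$ of order $p$. Then $f|_{BC}$ is null. If $H^*BS$ were finite over $H^*X$, its image in $H^*BC$ would be finite dimensional. This is impossible, because $H^*BC$ is finite over $H^*BS$ by the Evens–Venkov theorem. This proves the last sentence of Theorem C.

We now replace $S$ by $S_0$, and so assume that
$$\text{every endomorphism }\psi\sim\mathrm{id}_S\text{ is injective.} \tag{6}$$
Put $\omega=tf\in\{BS,BS\}$. Since $f\omega=f$, we have $c\omega=c$. In particular $\deg\omega=1$, and the coefficients of each mark $m_P(\omega)$ sum to $1$.

**Step 1: $m_P(\omega)$ is supported on homomorphisms $\psi\sim\iota_P$.** Precomposing the second equation of (1) with $f$ gives
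$$(f\wedge\omega)\Delta=(f,\mathrm{id})\circ\omega\quad\text{in }\{BS,X\times BS\}.$$
Write $m_P(\omega)=\sum a_\psi B\psi$, and let $f_n\colon BS\to X_n$ be induced by $f$. Project to $X_n\times BS$ and take marks. By (M1),
$$\sum a_\psi\,(f_n|_{BP})\otimes B\psi=\sum a_\psi\,(f_nB\psi)\otimes B\psi .$$
If $a_\psi\ne0$, then $f_nB\psi\simeq f_n|_{BP}$ for all $n$. So $\psi\sim\iota_P$ by (3).

**Step 2: every $[Q,\psi]$ occurring in $\omega$ has $\psi\sim\iota_Q$.** Let $\omega'$ be the sum of the terms that violate this. By (M2), the other terms contribute to $m_P(\omega)$ only homomorphisms equivalent to $\iota_P$. By Step 1, $m_P(\omega')$ is therefore supported on such homomorphisms, for every $P$. If $\omega'\ne0$, this contradicts (M3).

**Step 3: every $\psi\sim\iota_P$ is injective.** Choose a counterexample with $|P|$ maximal. By (6), $P\ne S$. We have
$$\omega|_{BP}=tfB\iota_P=tfB\psi=\omega\circ B\psi.$$
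By the double coset formula, every homomorphism in $m_P(\omega)$ therefore kills $\ker\psi$. So the coefficients of the noninjective homomorphisms in $m_P(\omega)$ sum to $1$.

Now compute this sum by (M2). Terms $[Q,\chi]$ of $\omega$ with $|Q|>|P|$ have $\chi$ injective, by Step 2 and maximality, so they contribute nothing to it. The only other terms that contribute to $m_P(\omega)$ have the form $a[P,\chi]$. Each adds either $0$ or $a|W_SP|$ to the sum. As $p$ divides $|W_SP|$, this is a contradiction.

**Step 4: saturation.** By Step 3, the sets
$$\operatorname{Hom}_{\mathcal F}(P,Q)=\{\varphi\colon P\to Q\mid\iota_Q\varphi\sim\iota_P\}$$
define a fusion system $\mathcal F$ over $S$. The element $\omega=tf$ is right stable by the definition of $\mathcal F$. It is $\mathcal F$-generated by Step 2.

Let $\Lambda\subseteq A(S,S)$ be the group of $\mathcal F$-generated, right stable elements. It is defined by linear equations over $\mathbb Z$, so $\omega\in\Lambda\otimes\mathbb Z_p$ by flatness. Since $\deg\omega=1$, some $\Omega\in\Lambda$ has degree prime to $p$.

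Taking opposite bisets sends $[P,\varphi]$ to $[\varphi P,\varphi^{-1}]$. It preserves $\mathcal F$-generated elements and their degrees, and exchanges left and right stability. Thus $\Omega^{\rm op}\circ\Omega$ is $\mathcal F$-generated, stable on both sides, and of degree prime to $p$. By (F4), $\mathcal F$ is saturated.

**Step 5: conclusion.** Let $\omega'\in\{BS,BS\}$ be $\mathcal F$-generated with $c\omega'=c$. By Corollary 3.2 for $Y=*$, the coefficients of the terms $[Q,\varphi]$ of $\omega'$, for $Q$ in a fixed conjugacy class, sum to $1$ if $Q=S$ and to $0$ otherwise. Hence $g\omega'=g$ for every map $g$ out of $BS$ such that $gB\varphi\simeq g|_{BQ}$ for all $\varphi\in\operatorname{Hom}_{\mathcal F}(Q,S)$.

This applies to $\omega'=\omega$. It also applies to $\omega'=\omega_{\mathcal F}$, since $\theta\omega_{\mathcal F}=\theta$ gives $c\omega_{\mathcal F}=c$. We obtain
$$f\omega_{\mathcal F}=f,\qquad\theta\omega=\theta.$$
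Put $e=ft_{\mathcal F}$ and $e'=\theta t$. Then
$$ee'=f\omega_{\mathcal F}t=ft=1,\qquad e'e=\theta\omega t_{\mathcal F}=\theta t_{\mathcal F}=1,\qquad e\theta=f\omega_{\mathcal F}=f.$$
So $e$ is an equivalence satisfying condition (2) of Theorem A. It is therefore induced by a homotopy equivalence $h\colon B\mathcal F\to X$. Finally, $h\theta\simeq f$ by Theorem B(2). ∎

Together with the converse in [R3], this shows that a $p$-complete space is the classifying space of a saturated fusion system if and only if it receives a map from the classifying space of a finite $p$-group that has a retractive transfer.
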